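# The Hardy space has no well-localized wavelet Riesz basis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no Schwartz function generates a wavelet Riesz basis of the Hardy space $H^2(\mathbb R)$. This answers Problem 2.2 in Bownik and Rzeszotnik's list of open problems in wavelet theory. More precisely, if finitely many functions generate such a basis, with arbitrary translations and dilations, then one of them satisfies $\int|x||\psi(x)|^2dx=\infty$. The exponent is sharp. The same conclusion holds in every nonzero proper closed translation-invariant subspace of $L^2(\mathbb R)$. As a companion result, we extend the classical and quantitative Balian–Low theorems to Gabor systems over arbitrary point sets in every dimension.

## 1. Introduction

### 1.1 The problem

Write $\hat f(\xi)=\int f(x)e^{-2\pi ix\xi}dx$. By Wiener's theorem, the closed translation-invariant subspaces of $L^2(\mathbb R)$ are the spaces
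$$V_E=\{f:\hat f=0\text{ a.e. outside }E\}.$$
Put $H^2=V_{(0,\infty)}$ and $H^2_-=V_{(-\infty,0)}$.

Meyer constructed orthonormal Schwartz wavelets for $L^2(\mathbb R)$ and asked whether $H^2$ has any. Auscher [1] showed that it has none. The corresponding question for Riesz bases goes back to Seip [19] and is Problem 2.2 of [8]:

> Is there a Schwartz function $\psi$ such that $\{2^{j/2}\psi(2^jx-m)\}_{j,m\in\mathbb Z}$ is a Riesz basis of $H^2$?

To my knowledge, the best previous results are the following.

* Auscher [1] excluded orthonormal wavelets for which $|\hat\psi|$ is continuous and $O(|\xi|^{-1/2-\varepsilon})$. He also excluded regular biorthogonal wavelets, whose dual basis is again a wavelet system. The dual of a wavelet Riesz basis need not have this form, and then his dimension-function method does not apply (see [8]).
* Seip's density theorems for Bergman spaces [20] exclude Riesz bases over arbitrary point sets for the particular wavelets $(x+i)^{-1-\beta}$, $\beta>0$.

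### 1.2 Main result

For $z=b+ia$ in the upper half-plane $\mathbb H$, put $\psi_z(x)=a^{-1/2}\psi((x-b)/a)$.

**Theorem A.** *Let $\psi^1,\dots,\psi^K\in L^2(\mathbb R)$ satisfy*
$$\int|x||\psi^k(x)|^2dx<\infty,\qquad\text{that is,}\qquad \widehat{\psi^k}\in H^{1/2}(\mathbb R).$$
*Let $\Lambda_1,\dots,\Lambda_K\subset\mathbb H$ be arbitrary countable sets, and let $\mathcal W=(\psi^k_z)_{1\le k\le K,\ z\in\Lambda_k}$. Let $V\ne\{0\}$ be a closed translation-invariant subspace of $L^2(\mathbb R)$ containing $\mathcal W$.*

(i) *If $\mathcal W$ is a frame for $V$, then $V$ is $L^2(\mathbb R)$, $H^2$ or $H^2_-$.*

(ii) *If $\mathcal W$ is a Riesz basis for $V$, then $V=L^2(\mathbb R)$.*

Taking $K=1$ and $\Lambda_1=\{2^j(m+i):j,m\in\mathbb Z\}$ answers the problem in the negative. The theorem needs no smoothness of the generators, no structure in the point sets, and no assumption on the dual basis.

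The theorem is sharp in two respects.

* The function with $\hat\psi=1_{[1,2]}$ generates a dyadic orthonormal basis of $H^2$, and $\int|x|^s|\psi|^2<\infty$ for all $0\le s<1$.
* Every space listed occurs with a Schwartz generator. Meyer's wavelet gives a basis of $L^2$, and its projections give Parseval frames for $H^2$ and $H^2_-$.

### 1.3 A companion result for Gabor systems

For $\lambda=(y,\omega)\in\mathbb R^{2d}$ put $\pi(\lambda)g(x)=e^{2\pi i\omega\cdot x}g(x-y)$, and let $\mathcal G(g,\Lambda)=(\pi(\lambda)g)_{\lambda\in\Lambda}$. If this is a frame for $L^2(\mathbb R^d)$, the Beurling densities satisfy $1\le D^-(\Lambda)\le D^+(\Lambda)<\infty$ [10].

**Theorem B.** *Let $g\in L^2(\mathbb R^d)$ and $\Lambda\subset\mathbb R^{2d}$ be arbitrary, and suppose $\mathcal G(g,\Lambda)$ is a frame for $L^2(\mathbb R^d)$ with bounds $A\le B$. Then for all $R,L>0$ with $RL\ge1$,*
$$1-\frac1{D^-(\Lambda)}+\frac8A\left(\int_{|x_1|>R}|g|^2+\int_{|\xi_1|>L}|\hat g|^2\right)\ge\frac c{RL},$$
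*where $c>0$ depends only on $B/A$.*

**Corollary C.** *Suppose that $\int|x_1|^p|g|^2$ and $\int|\xi_1|^q|\hat g|^2$ are finite for some $p,q\in(1,\infty)$ with $1/p+1/q=1$. Alternatively, suppose that $\int|x_1||g|^2<\infty$ and $\hat g$ has compact support. Then every frame $\mathcal G(g,\Lambda)$ has $D^-(\Lambda)>1$, and no $\mathcal G(g,\Lambda)$ is a Riesz basis of $L^2(\mathbb R^d)$.*

The previously known cases are as follows.

* For Riesz bases over $\mathbb Z^{2d}$, the tail bound is due to Nitzan and Olsen [18] ($d=1$) and Temur [21]. For $\mathbb Z^2$, the corollary is due to Gautam [12] and, at the endpoint, to [6].
* For general lattices, the case $p=q=2$ follows from [14] and [17], as observed in [9].
* For arbitrary sets, strict density was known for windows in the Feichtinger algebra [2, 15]. See [11] for smooth vectors on nilpotent groups.

To guarantee membership in the Feichtinger algebra, one needs time and frequency moments of order greater than $2d$. Corollary C needs only the classical order $2$.

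### 1.4 Method

The starting point is an idea of Hardin, Northington and Powell [16], which builds on [7]. They sum $H^{1/2}$ energies over a lattice, and then use the fact that an integer-valued quantity with finite $H^{1/2}$ energy cannot jump.

We sum these energies over scales, and replace periodization by averaging over translations. Their argument then shows that $1_E$ cannot jump at a nonzero frequency, which gives A(i).

At frequency zero a jump is possible for frames, so a different integer is needed. We use the Fredholm index of the shift on $H^2$. After passing to a suitable weak limit in the sense of Beurling, the $H^{1/2}$ condition makes the shift a Hilbert–Schmidt perturbation of a diagonal operator. This is impossible.

The proof of Theorem B is logically independent. It uses a trace per unit volume in place of the index, in the spirit of Battle's commutator proof [4] and of the noncommutative Chern number [5].

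## 2. Two lemmas

For measurable $\Omega\subset\mathbb R$, put
$$[F]_\Omega^2=\int_\Omega\int_\Omega\frac{|F(\xi)-F(\eta)|^2}{|\xi-\eta|^2}\,d\xi\,d\eta .$$
Plancherel's theorem and a change of variables give
$$[\hat\psi]_{\mathbb R}^2=4\pi^2\int|x||\psi|^2,\qquad [F(a\,\cdot)]_\Omega=[F]_{a\Omega}.\tag{1}$$
If $F=0$ a.e. on a set $Z\subset\Omega$ of positive measure, restricting $\eta$ to $Z$ gives
$$\int_\Omega|F|^2\le\frac{(\operatorname{diam}\Omega)^2}{|Z|}\,[F]_\Omega^2.\tag{2}$$
If $\Omega\subset\mathbb R\setminus\{0\}$ is compact, its dyadic dilates have bounded overlap, so
$$\sum_{j\in\mathbb Z}[F]_{2^j\Omega}^2\le C_\Omega[F]_{\mathbb R}^2.\tag{3}$$

Partition $\mathbb H$ into the boxes
$$Q_{j,m}=\{b+ia:\ 2^j\le a<2^{j+1},\ m2^j\le b<(m+1)2^j\},$$
and put $P_n=\bigcup_{|j|,|m|\le n}Q_{j,m}$.

In this section $\psi\neq0$, $\int(1+|x|)|\psi|^2<\infty$, and $(\psi_z)_{z\in\Lambda}$ is a Bessel sequence with bound $B$. Let
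$$\mathcal S_j=\{\operatorname{Im}z:z\in\Lambda\}\cap[2^j,2^{j+1}).$$
For real $t$, the system over $\Lambda-t$ is a translate of the original system and has the same bounds.

**Lemma 1.** *There is $N$ such that $\#((\Lambda-t)\cap Q_{j,m})\le N$ for all $t,j,m$. For every continuous $F\ge0$ on $\mathbb H$ and every $n$,*
$$\limsup_{L\to\infty}\frac1L\int_0^L\sum_{z\in(\Lambda-t)\cap P_n}F(z)\,dt\le N\sum_j2^{-j}\sup_{a\in\mathcal S_j}\int_{\mathbb R}F(b+ia)\,db,\tag{4}$$
*where an empty supremum is zero.*

*Proof.* The map $z\mapsto\psi_z$ is continuous into $L^2$. Cover $\overline{Q_{0,0}}$ by finitely many sets, on each of which $\|\psi_z-\psi_{z_0}\|\le\|\psi\|/2$ for some $z_0$. On such a set $|\langle\psi_z,\psi_{z_0}\rangle|\ge\|\psi\|^2/2$. By the Bessel inequality, the set contains at most $4B/\|\psi\|^2$ points of $\Lambda$. Affine changes of variable act unitarily, so the resulting bound holds for every box and every $t$.

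For (4), choose $r$ with $P_n\subset\{|\operatorname{Re}z|\le r\}$. A point of $\Lambda$ with height in $\mathcal S_j$ contributes only if $|j|\le n$ and its real part lies in $[-r,L+r]$. There are at most $N(2+2^{-j}(L+2r))$ such points. Each contributes at most $\sup_{a\in\mathcal S_j}\int F(b+ia)\,db$ to the integral in $t$. Divide by $L$ and let $L\to\infty$. ∎

**Lemma 2.** *Suppose in addition that $\psi_z\in V_E$ for all $z\in\Lambda$, where $|\mathbb R\setminus E|>0$. If $\hat f\in C_c^\infty(\mathbb R\setminus\{0\})$, then*
$$\sum_{j:\,\mathcal S_j\ne\emptyset}\ \sum_m\ \sup_{z\in Q_{j,m}}|\langle f,\psi_z\rangle|^2<\infty.$$

*Proof.* Make three choices:

* a compact set $Z\subset\mathbb R\setminus(E\cup\{0\})$ of positive measure;
* a function $\chi\in C_c^\infty(\mathbb R\setminus\{0\})$ equal to $1$ on $r\operatorname{supp}\hat f$ for all $r\in[1,2]$;
* a compact set $\Omega\subset\mathbb R\setminus\{0\}$ containing a neighbourhood of $\operatorname{supp}\chi$ and all the sets $rZ$, $r\in[1,2]$.

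Put
$$\varepsilon_j=[\hat\psi]_{2^j\Omega}^2+\int_{2^j\Omega}|\hat\psi|^2.$$
By (1), (3) and bounded overlap, $\sum_j\varepsilon_j<\infty$. The constants below do not depend on $j$.

Fix $j$ and $a_0\in\mathcal S_j$. Then $\hat\psi=0$ a.e. on $a_0Z\subset2^j\Omega$, so (2) gives
$$2^{-j}\int_{2^j\Omega}|\hat\psi|^2\le C\varepsilon_j.\tag{5}$$

For any $F$ we have
$$[\chi F]_{\mathbb R}^2\le C\Big([F]_\Omega^2+\int_\Omega|F|^2\Big).$$
Indeed, for $\xi,\eta\in\Omega$ use
$$|(\chi F)(\xi)-(\chi F)(\eta)|\le\|\chi\|_\infty|F(\xi)-F(\eta)|+\|\chi'\|_\infty|\xi-\eta||F(\eta)|.$$
For the remaining pairs, use that $\operatorname{supp}\chi$ has positive distance from $\mathbb R\setminus\Omega$.

Define $\phi$ by $\hat\phi(\xi)=\chi(2^{-j}\xi)\hat\psi(\xi)$. The estimate just proved, applied to $F=\hat\psi(2^j\cdot)$, together with (1) and (5), gives
$$\int(1+2^{-j}+|y|)\,|\phi(y)|^2dy\le C\varepsilon_j.\tag{6}$$

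Let $z=b+ia\in Q_{j,m}$. The choice of $\chi$ gives $\langle f,\psi_z\rangle=\langle f,\phi_z\rangle$. By Cauchy–Schwarz,
$$|\langle f,\psi_z\rangle|^2=a\left|\int f(b+ay)\overline{\phi(y)}\,dy\right|^2\le\|f\|_1\int|f(b+ay)||\phi(y)|^2dy.$$
Now $|b+ay|\ge2^j(|m|-1-2|y|)$ and $|f(x)|\le C(1+|x|)^{-2}$. Hence
$$\sum_m\sup_{b+ia\in Q_{j,m}}|f(b+ay)|\le C(1+|y|+2^{-j}).$$
By (6), the $j$-th term of the sum in the lemma is at most $C\varepsilon_j$. ∎

In the next two sections we discard any zero generators. We apply the lemmas to each pair $(\psi^k,\Lambda_k)$, with a common $N$.

## 3. Proof of Theorem A(i)

Let $\mathcal W$ be a frame for $V_E\ne L^2(\mathbb R)$, with lower bound $A$. We show that in each open half-line, either $E$ or its complement is null.

Suppose both have positive measure in one half-line. Choose a compact interval $I$ in that half-line whose interior contains a density point of each. Slide a short interval from one density point to the other. By continuity, we obtain arbitrarily short intervals $J\subset I$ with
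$$|J\cap E|=|J\setminus E|=|J|/2.$$

Fix such a $J$. Choose $f$ with $\hat f$ smooth and supported in $J$, such that $0\le\hat f\le1$ and $\int_E|\hat f|^2\ge|J|/4$. Put $F_k(z)=|\langle f,\psi^k_z\rangle|^2$.

Every translate of $\mathcal W$ is a frame for $V_E$ with the same bounds. Applying the lower bound to the projection of $f$ onto $V_E$ gives
$$\frac{A|J|}4\le\sum_k\sum_{z\in\Lambda_k-t}F_k(z)\qquad(t\in\mathbb R).\tag{7}$$
By Lemmas 1 and 2, the contribution of the points outside $P_n$ tends to zero as $n\to\infty$, uniformly in $t$.

If $a$ is the height of a point of $\Lambda_k$, then $\widehat{\psi^k}(a\,\cdot)$ vanishes a.e. on $J\setminus E$. Plancherel's theorem, (2) and (1) give
$$\int F_k(b+ia)\,db=a\int|\hat f(\xi)|^2|\widehat{\psi^k}(a\xi)|^2d\xi\le2a|J|\,[\widehat{\psi^k}]_{aJ}^2.$$
Average (7) in $t$, apply (4), and let $n\to\infty$. After dividing by $|J|$, we obtain
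$$\frac A4\le4N\sum_k\sum_j\ \sup_{2^j\le a<2^{j+1}}[\widehat{\psi^k}]_{aJ}^2.\tag{8}$$

Now let $|J|\to0$. Each term on the right tends to zero by absolute continuity of the integral. The terms are dominated by $[\widehat{\psi^k}]^2_{2^jI'}$, where $I'=\bigcup_{1\le r\le2}rI$, and these are summable by (3). So the right side of (8) tends to zero, a contradiction. ∎

## 4. Proof of Theorem A(ii)

By part (i) and complex conjugation, it suffices to exclude $V=H^2$. Suppose that $\mathcal W$ is a Riesz basis of $H^2$ with bounds $A,B$.

Let $u(z)=(z-i)/(z+i)$, and let $M$ be multiplication by $u$ on $H^2$. This is an isometry with range $\{f\in H^2:f(i)=0\}$. Thus $M$ is Fredholm of index $-1$.

**Step 1. The wavelets are approximate eigenvectors of $M$.** For $z=b+ia$ define the continuous function
$$F_k(z)=\|(u-u(z))\psi^k_z\|_2^2=\int|u(b+ax)-u(b+ia)|^2|\psi^k(x)|^2dx.$$
With $r=(1+x^2)^{1/2}$, we have
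$$|u(b+ax)-u(b+ia)|^2=\frac{4a^2r^2}{\big((b+ax)^2+1\big)\big(b^2+(a+1)^2\big)}.$$
The semigroup law for the Poisson kernel gives
$$\int|u(b+ax)-u(b+ia)|^2db=\frac{4\pi a^2r^2(a+2)}{(a+1)\big(a^2x^2+(a+2)^2\big)}\le8\pi\min(1,a^2r^2).$$
Summing two geometric series gives $\sum_j2^{-j}\min(1,4^{j+1}r^2)\le8r$. So the right side of (4), applied to $F_k$ and summed over $k$, is at most
$$C_0=64\pi N\sum_k\int(1+x^2)^{1/2}|\psi^k(x)|^2dx<\infty.$$
Consequently, for each $n$ there is $t_n\in\mathbb R$ with
$$\sum_k\sum_{z\in(\Lambda_k-t_n)\cap P_n}F_k(z)\le C_0+1.\tag{9}$$

**Step 2. Passage to a limit basis.** Each set $(\Lambda_k-t_n)\cap Q_{j,m}$ has at most $N$ points. By a diagonal argument, pass to a subsequence such that, for every $(k,j,m)$, the number of these points is eventually constant and the points, suitably listed, converge in $\overline{Q_{j,m}}$.

List all the limits, with multiplicity, as $(z_\iota)_{\iota\in\mathcal I}$. Let $k_\iota$ be the corresponding labels, and put $h_\iota=\psi^{k_\iota}_{z_\iota}\in H^2$.

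The Riesz inequalities for finite sums pass to the limit. So $(h_\iota)$ is a Riesz sequence with bounds $A,B$.

If $\hat f\in C_c^\infty(0,\infty)$, Lemma 2 permits dominated convergence over the boxes, and
$$\sum_\iota|\langle f,h_\iota\rangle|^2=\lim_n\sum_k\sum_{z\in\Lambda_k-t_n}|\langle f,\psi^k_z\rangle|^2\ge A\|f\|^2.$$
Such $f$ are dense in $H^2$ and $(h_\iota)$ is Bessel, so the lower bound holds on all of $H^2$. Therefore $(h_\iota)$ is a Riesz basis of $H^2$.

Every finite collection of boxes eventually lies in $P_n$. Thus (9) and the continuity of $F_k$ give
$$\sum_\iota\|Mh_\iota-u(z_\iota)h_\iota\|^2\le C_0+1.\tag{10}$$

**Step 3. The index.** Let $T:\ell^2(\mathcal I)\to H^2$ be the isomorphism with $Te_\iota=h_\iota$. Let $\Delta$ be the bounded diagonal operator with entries $u(z_\iota)$.

By (10), $MT-T\Delta$ is Hilbert–Schmidt. Hence $\Delta$ is a compact perturbation of $T^{-1}MT$, and so it is Fredholm of index $-1$. But a diagonal operator satisfies $\ker\Delta=\ker\Delta^*$, so its index is $0$. This contradiction proves Theorem A. ∎

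## 5. Proof of Theorem B

Rescale $g$ so that $A=1$. Constants $C$ now depend only on $B$. Put $D=D^-(\Lambda)$, and let $\varepsilon$ be the sum of the two tail integrals in the theorem. Since $D^+(\Lambda)<\infty$, unit cubes contain boundedly many points of $\Lambda$.

Call $h\in L^2(\mathbb R^d)$ a *Bessel window* if $T_he_\lambda=\pi(\lambda)h$ defines a bounded operator $\ell^2(\Lambda)\to L^2$. Put $T=T_g$.

### 5.1 An algebra with a trace

Call a bounded family $(v_\alpha)$ in $\ell^2(\Lambda)$ *concentrated* at centres $z_\alpha\in\mathbb R^{2d}$ if
$$\lim_{r\to\infty}\sup_\alpha\sum_{|\mu-z_\alpha|>r}|v_\alpha(\mu)|^2=0.$$
Let $\mathcal A$ consist of the bounded operators $M$ on $\ell^2(\Lambda)$ for which both $(Me_\lambda)$ and $(M^*e_\lambda)$ are concentrated at the centres $\lambda$.

Up to a uniformly small error, each member of a concentrated family is a combination of boundedly many $e_\mu$ near its centre, with bounded coefficients. So operators in $\mathcal A$ preserve concentration, and $\mathcal A$ is closed under products. It is also closed under sums, adjoints and norm limits. Thus $\mathcal A$ is a unital $C^*$-algebra.

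Choose cubes $\Omega_n$ with sides tending to infinity such that $\Lambda_n=\Lambda\cap\Omega_n$ satisfies $\#\Lambda_n/|\Omega_n|\to D$. Taking the limit along a free ultrafilter, define the state
$$\tau(M)=\lim_n\frac1{\#\Lambda_n}\sum_{\lambda\in\Lambda_n}M_{\lambda\lambda}.$$

This is a trace on $\mathcal A$. Indeed, in $\sum_\mu M_{\lambda\mu}M'_{\mu\lambda}$, the terms with $|\lambda-\mu|>r$ contribute uniformly little for large $r$, by Cauchy–Schwarz. After they are removed, the double sums defining $\tau(MM')$ and $\tau(M'M)$ differ only in pairs within distance $r$ of $\partial\Omega_n$. There are $o(|\Omega_n|)$ such pairs.

Write $\|M\|_\tau=\tau(M^*M)^{1/2}$. As for any tracial state,
$$\|M^*\|_\tau=\|M\|_\tau,\qquad|\tau(SM)|\le\|M\|\,\tau(S)\quad(M,S\in\mathcal A,\ S\ge0).\tag{11}$$

We use the following standard fact [13, Theorem 12.2.1]: for $h\in L^2$ and Schwartz $f$,
$$\sum_{n\in\mathbb Z^{2d}}\ \sup_{z\in n+[0,1]^{2d}}|\langle h,\pi(z)f\rangle|^2<\infty.$$
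It shows that, for a Bessel window $h$, the family $(T_h^*\pi(z)f)_{z\in\mathbb R^{2d}}$ is concentrated at the centres $z$. Since $T_h$ is bounded, this extends by approximation to every $f\in L^2$. In particular, $T_h^*T_{h'}\in\mathcal A$ for all Bessel windows $h,h'$.

The spectrum of $T^*T$ lies in $\{0\}\cup[1,B]$. Let $w(0)=0$ and $w(x)=x^{-1/2}$ on $[1,B]$, and put $W=Tw(T^*T)$. Then $WW^*=I$, and $\Pi=W^*W$ is a projection in $\mathcal A$.

Let $\mathcal E$ be the space of bounded $X:\ell^2(\Lambda)\to L^2$ with $W^*X\in\mathcal A$. It contains $T_h$ for every Bessel window $h$. Moreover $\mathcal E\mathcal A\subset\mathcal E$, and $X^*X'\in\mathcal A$ for $X,X'\in\mathcal E$.

We need the density formula of Balan, Casazza, Heil and Landau [3]:
$$\tau(\Pi)=1/D.\tag{12}$$
Here is a proof. Fix a unit vector $f\in L^2$ and put $\kappa(\lambda,z)=|\langle We_\lambda,\pi(z)f\rangle|^2$. Then
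$$\sum_\lambda\kappa(\lambda,z)=1,\qquad\int\kappa(\lambda,z)\,dz=\Pi_{\lambda\lambda}.$$
In both expressions, the part with $|\lambda-z|>r$ tends to zero uniformly as $r\to\infty$. For the sum, this holds because $W^*\pi(z)f=w(T^*T)T^*\pi(z)f$ is concentrated. For the integral, $We_\lambda$ is uniformly approximated by bounded combinations of boundedly many $\pi(\mu)g$ with $\mu$ near $\lambda$.

Hence both $|\Omega_n|$ and $\sum_{\lambda\in\Lambda_n}\Pi_{\lambda\lambda}$ equal $\sum_{\lambda\in\Lambda_n}\int_{\Omega_n}\kappa\,dz+o(|\Omega_n|)$. This proves (12).

### 5.2 Smoothing the window

On $L^2$, let $U_1(s)$ be multiplication by $e^{2\pi isx_1}$, and let $U_2(s)$ be the Fourier multiplier $e^{2\pi is\xi_1}$. On $\ell^2(\Lambda)$, let $\Delta_1(s)$ and $\Delta_2(s)$ be diagonal, with entries $e^{2\pi isy_1}$ and $e^{2\pi is\omega_1}$ at $\lambda=(y,\omega)$. Direct computation gives
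$$U_j(s)T_h\Delta_j(-s)=T_{U_j(s)h},\qquad U_2(t)U_1(s)=e^{2\pi ist}U_1(s)U_2(t).\tag{13}$$

For an operator $X$ between any two of these spaces, conjugate by the $j$-th group, using $U_j$ on $L^2$ and $\Delta_j$ on $\ell^2$. Let $\delta_jX$ be the derivative at $s=0$ in operator norm, when it exists.

The maps $\delta_j$ obey the Leibniz rule and commute with adjoints. Diagonal conjugation preserves $\mathcal A$ and fixes diagonal entries. So for differentiable $M\in\mathcal A$,
$$\delta_jM\in\mathcal A,\qquad\tau(\delta_jM)=0.\tag{14}$$

For a Schwartz function $\Phi$ on $\mathbb R^2$, put
$$g_\Phi=\iint\Phi(s,t)U_1(s)U_2(t)g\,ds\,dt,\qquad Y_\Phi=T_{g_\Phi}.$$
By (13), $\|Y_\Phi\|\le\sqrt B\,\|\Phi\|_1$. Conjugation by the two groups at time $r$ replaces $\Phi$ by $\Phi(s-r,t)$ and $e^{2\pi irs}\Phi(s,t-r)$, respectively. Therefore
$$\delta_1Y_\Phi=Y_{-\partial_s\Phi},\qquad\delta_2Y_\Phi=Y_{(2\pi is-\partial_t)\Phi}.\tag{15}$$

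Fix $\theta\in C_c^\infty(\mathbb R)$ with $0\le\theta\le1$ and $\theta=1$ on $[-1,1]$. Take $\Phi(s,t)=RL\,\hat\theta(Rs)\hat\theta(Lt)$ and $Y=Y_\Phi$. The window $g_\Phi$ is obtained from $g$ by applying the Fourier multiplier $\theta(\xi_1/L)$ and then multiplying by $\theta(x_1/R)$. Hence
$$\|g-g_\Phi\|_2^2\le2\varepsilon.\tag{16}$$
From (15) and $1/R\le L$, we get
$$\|Y\|\le C,\quad\|\delta_1Y\|\le CR,\quad\|\delta_2Y\|\le CL,\quad\|\delta_1\delta_2Y\|+\|\delta_2\delta_1Y\|\le CRL,\tag{17}$$
and
$$\delta_2\delta_1Y-\delta_1\delta_2Y=2\pi iY.\tag{18}$$
All these operators lie in $\mathcal E$.

### 5.3 An approximate inverse with small defect

Fix a smooth $\varphi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1/8]$ and to $0$ on $[1/4,\infty)$. Choose a real $\zeta\in C_c^\infty(\mathbb R)$, depending only on $B$, with $x\zeta(x)=1-\varphi(x)$ on $[0,B\|\hat\theta\|_1^4]$. This interval contains the spectra of $Y^*Y$ and $YY^*$. Put
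$$G=\zeta(Y^*Y)Y^*,\qquad S_0=I-GY=\varphi(Y^*Y),\qquad S_1=I-YG=\varphi(YY^*).$$

For $H=Y^*Y$, Duhamel's formula gives $\|\delta_je^{2\pi irH}\|\le2\pi|r|\,\|\delta_jH\|$. Since $\zeta(H)=\int\hat\zeta(r)e^{2\pi irH}dr$, the operator $G$ is differentiable, and
$$\|G\|\le C,\qquad\|\delta_1G\|\le CR,\qquad\|\delta_2G\|\le CL.\tag{19}$$
By the Leibniz rule and (14), $G^*$ and $\delta_jG^*$ lie in $\mathcal E$.

Put $Z=W^*Y\in\mathcal A$. Then
$$S_0=\varphi(Z^*Z),\qquad\varphi(ZZ^*)=(I-\Pi)+W^*S_1W.$$
In particular $W^*S_1W\in\mathcal A$. Set $\sigma_0=\tau(S_0)$ and $\sigma_1=\tau(W^*S_1W)$. The trace property and polynomial approximation give $\tau(\varphi(Z^*Z))=\tau(\varphi(ZZ^*))$. So by (12),
$$\sigma_0=1-1/D+\sigma_1\ge\sigma_1.\tag{20}$$

To bound $\sigma_1$, let $X=S_1^{1/2}W=W(W^*S_1W)^{1/2}\in\mathcal E$. Then $\|X\|\le1$ and $\tau(X^*X)=\sigma_1$. Since $TT^*\ge I$ and $x\varphi(x)\le\varphi(x)/4$,
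$$\|T^*X\|_\tau\ge\sqrt{\sigma_1},\qquad\|Y^*X\|_\tau\le\tfrac12\sqrt{\sigma_1}.$$
On the other hand, (11) gives
$$\|(T-Y)^*X\|_\tau^2=\|X^*(T-Y)\|_\tau^2\le\tau\big((T-Y)^*(T-Y)\big)=\|g-g_\Phi\|_2^2.$$
The triangle inequality and (16) yield $\sigma_1\le8\varepsilon$. Thus
$$\sigma_0\le1-1/D+8\varepsilon.\tag{21}$$

### 5.4 A lower bound for the defect

Multiply (18) by $G$, take traces, and integrate by parts using (14):
$$2\pi i(1-\sigma_0)=\tau\big((\delta_1G)(\delta_2Y)\big)-\tau\big((\delta_2G)(\delta_1Y)\big).\tag{22}$$
Differentiating $GY=I-S_0$ and multiplying on the right by $G$ gives
$$\delta_jG=-G(\delta_jY)G-(\delta_jS_0)G+(\delta_jG)S_1.$$
For $\{j,l\}=\{1,2\}$, another use of (14) gives
$$\tau\big((\delta_jG)(\delta_lY)\big)=-\tau\big((G\delta_jY)(G\delta_lY)\big)+\tau\big(S_0\,\delta_j(G\delta_lY)\big)+\tau\big((\delta_jG)S_1\delta_lY\big).$$
We treat the three terms on the right in turn.

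* The first is symmetric in $j,l$ by the trace property, so it cancels in (22).
* The second has modulus at most $CRL\,\sigma_0$, by (11), (17) and (19).
* The third is the trace of the product of $(\delta_jG)W$, $W^*S_1W$ and $W^*\delta_lY$, all of which lie in $\mathcal A$. By the same estimates and (20), its modulus is at most $CRL\,\sigma_1\le CRL\,\sigma_0$.

Hence $2\pi(1-\sigma_0)\le CRL\,\sigma_0$. Since $RL\ge1$, this gives $\sigma_0\ge c/(RL)$. Together with (21), it proves Theorem B. ∎

*Proof of Corollary C.* In the first case take $R=n^{1/p}$ and $L=n^{1/q}$. In the second, fix $L$ so large that the frequency tail vanishes, and take $R=n$. In both cases the tails are $o(1/(RL))$ as $n\to\infty$, so Theorem B excludes $D=1$. For a Riesz basis $\Pi=I$, and (12) would give $D=1$. ∎
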